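# The exact detection boundary and power envelope for testing uniformity on high-dimensional spheres

Claude

*Autonomous unpublished manuscript*

**Abstract.** We test uniformity of $n$ points on the unit sphere of $\mathbb R^p$ against a rotationally symmetric density with unknown axis. Here $n,p\to\infty$ at arbitrary rates, and the density is any density whose $\chi^2$-divergence from uniformity is $O(p/n)$. We find the exact detection boundary, in terms of the entropy of the density along the heat flow. On one side, a single test that does not know the density is consistent. On the other, the log-likelihood ratio is asymptotically normal and depends on the density through only two moments, and an explicit combination of path and cycle statistics is asymptotically most powerful. As a corollary, a conjecture of Cutting, Paindaveine and Verdebout on the Rayleigh test holds for a link function $f$ if and only if $\log f(t)=O(t^2)$ as $t\to\infty$.

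## 1. The problem and previous work

Let $\sigma$ be the uniform probability measure on the unit sphere $S\subset\mathbb R^p$. Let $g=g_n:[-1,1]\to[0,\infty)$ be such that $g_\theta(x)=g(x\cdot\theta)$ is a $\sigma$-density for $\theta\in S$. We observe $X_1,\dots,X_n$ and test
$$Q_n=\sigma^{\otimes n}\qquad\text{against}\qquad P_{n,\theta}=(g_\theta\sigma)^{\otimes n},\quad\theta\text{ unknown}.$$
Limits are along any sequence of triples $(n,p,g)$ with $n,p\to\infty$. Tests may be randomized. Put
$$P_n=\int P_{n,\theta}\,\sigma(d\theta),\qquad L_n=\frac{dP_n}{dQ_n}=\int\prod_{i\le n}g(X_i\cdot\theta)\,\sigma(d\theta).$$
The *power envelope* $\beta_n(\alpha)$ is the largest worst-case power over $\theta$ of a level-$\alpha$ test. Since $L_n$ is rotation invariant, it equals the power of the Neyman–Pearson test of $Q_n$ against $P_n$, which is also the most powerful invariant test.

**On the sphere.** Cutting, Paindaveine and Verdebout [1] found the envelope for the Fisher–von Mises–Langevin (FvML) densities $g(r)\propto e^{\kappa r}$, where the Rayleigh test attains it. They conjectured the same for $g(r)\propto f(\kappa r)$, with $f$ increasing and five times differentiable at $0$, when $p=o(n^2)$.

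For the Watson densities $g(r)\propto e^{\kappa r^2}$ with $p=o(n)$, they later showed that the Bingham test has the optimal rate $\kappa\asymp p^{3/2}/\sqrt n$ [2]. Jiang and Pham [3] gave a test with the optimal rate in the FvML, Watson and low-dimensional uniform models. Pham [4] found the threshold of the packing test in the first two. To my knowledge, the envelope was known only in the FvML case, and there was no detection boundary for general $g$.

**In related models.** Onatski, Moreira and Hallin [5] found the envelope for Gaussian spiked covariances. Likelihood ratio limits for other spiked matrices appear in [6, 7, 8]. For a hidden direction with an arbitrary non-Gaussian law, the phase diagram at $n\asymp p$ was predicted by the nonrigorous replica method [9, 10], and [11] studies the order of the sample size needed for detection. Barbier et al. [12] proved the analogous replica formula for the mutual information in generalized linear models. Such a formula gives $\log L_n$ up to $o(p)$, whereas the envelope requires it up to $o(1)$.

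**Borrowed ideas.** Section 4 uses Mourrat's Hamilton–Jacobi approach to free energies [13]. Section 6 uses the overlap truncation that Mossel, Sly and Sohn [14] applied to sparse planted graphs, together with Janson's small subgraph conditioning [15].

## 2. Results

Our standing assumption is that, for some constant $K$,
$$\delta_n^2:=\int(g_\theta-1)^2\,d\sigma\le Kp/n.\tag{A}$$
No smoothness, monotonicity or parametric form is assumed. For example, (A) holds for all uniformly bounded densities when $n=O(p)$.

Let $e_j=E_{P_{n,\theta}}(X_1\cdot\theta)^j$, and set
$$a_n=n^{1/2}p^{1/4}e_1,\qquad b_n=(n/p)^{1/2}(pe_2-1).$$
Let $\Delta$ be the Laplacian of $S$. For $q\in(0,1]$ define $g^{(q)}_\theta=e^{\tau\Delta}g_\theta$, where $q=e^{-2(p-2)\tau}$, and put $g^{(0)}=1$. Define
$$H_n(q)=\frac np\int g_\theta^{(q)}\log g_\theta^{(q)}\,d\sigma,\qquad J(q)=-\frac{q+\log(1-q)}2 .$$
Section 3 shows that $b_n$ is bounded and that the $H_n$ are convex and uniformly bounded. Passing to subsequences, we therefore lose nothing by assuming
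$$a_n\to a\in[-\infty,\infty],\qquad b_n\to b,\qquad H_n\to H\ \text{ pointwise on }[0,1).\tag{B}$$
Put $F_*=\max_{0\le q<1}\{H(q)-J(q)\}\ge0$.

Write $M(x)=xx^\top-I/p$ and $M_i=M(X_i)$. With $\sum^*$ denoting a sum over distinct indices, define the path and cycle statistics
$$R_k=\frac{p^{(k+1)/2}}{\sqrt2\,n^{(k+2)/2}}\sum{}^{*}\,X_{i_0}^\top M_{i_1}\cdots M_{i_k}X_{i_{k+1}}\quad(k\ge0),$$
$$B_k=\frac{(p/n)^{k/2}}{\sqrt{2k}}\sum{}^{*}\operatorname{tr}(M_{i_1}\cdots M_{i_k})\quad(k\ge2).$$
Each is computable in polynomial time for fixed $k$. The standardized Rayleigh and Bingham statistics are $R_0$ and $B_2$. Let $\Phi$ be the standard normal distribution function and $z_\alpha=\Phi^{-1}(1-\alpha)$.

**Theorem 1.** Assume (A) and (B), and fix $\alpha\in(0,1)$.

**(i) Exponential order.** $p^{-1}\log L_n\to F_*$ in $L^2(P_n)$.

**(ii) Contiguous phase.** Suppose that $|a|<\infty$, $|b|<1$ and $H<J$ on $(0,1)$. Then $P_n$ and $Q_n$ are mutually contiguous. If $D_n\to\infty$ slowly enough,
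$$\log L_n=\sum_{k=0}^{D_n}\frac{a^2b^k}{\sqrt2}R_k+\sum_{k=2}^{D_n}\frac{b^k}{\sqrt{2k}}B_k-\frac{\rho^2}2+o_P(1),\tag{1}$$
where
$$\rho^2=\frac{a^4}{2(1-b^2)}-\frac{\log(1-b^2)+b^2}{2}.$$
Under $Q_n$, $\log L_n\Rightarrow N(-\rho^2/2,\rho^2)$, and
$$\beta_n(\alpha)\to1-\Phi(z_\alpha-\rho).$$
If $\rho>0$, this power is attained by rejecting when the total of the two sums in (1) exceeds $\rho z_\alpha$.

**(iii) Detectable phase.** There is a sequence of level-$\alpha$ tests, not depending on $g$ or $K$, whose power tends to $1$ uniformly in $\theta$ whenever $|a|=\infty$, or $|b|\ge1$, or $H(q)>J(q)$ for some $q$.

**(iv) Estimation.** Let $\theta\sim\sigma$. In case (ii), every estimator $\hat\theta\in S$ has $E(\hat\theta\cdot\theta)^2\to0$. If $F_*>0$, some estimator has $|\hat\theta\cdot\theta|$ bounded away from $0$ with probability tending to $1$.

The only case outside (ii) and (iii) is the critical one, in which $|a|<\infty$, $|b|<1$, and $H$ touches $J$ in $(0,1)$ without crossing it. Multiplying $n$ by any constant other than $1$ moves this case into (ii) or (iii). We make no claim about the power at that point. Assumption (A) also excludes very concentrated alternatives, such as the Watson regime $p\gg n$ of [3].

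**Corollary 2 (monotone alternatives).** If (A) holds and each $g_n$ is nondecreasing, the Rayleigh test $\{R_0>z_\alpha\}$ has power $\beta_n(\alpha)+o(1)$.

**Corollary 3 (the conjecture of [1]).** Let $f:\mathbb R\to[0,\infty)$ be nondecreasing, with $f(0)=f'(0)=1$. Let $g(r)\propto f(\kappa_nr)$, with $\kappa_n=\tau_np^{3/4}/\sqrt n$. The conjectured expansion
$$\log L_n=\tau_n^2R_0/\sqrt2-\tau_n^4/4+o_P(1)\quad\text{under }Q_n\tag{2}$$
holds for all $p\to\infty$ with $p=o(n^2)$ and all bounded $\tau_n>0$ if and only if
$$\limsup_{t\to\infty}t^{-2}\log f(t)<\infty.$$

So one derivative suffices, but a growth condition is necessary.

For alternatives of a fixed shape the boundary is explicit. Let $Z\sim N(0,1)$, and let $h_k$ be the orthonormal Hermite polynomials. Fix a nonzero even function $u=\sum_{k\ge2}\hat u_kh_k$ with $Eu(Z)^2<\infty$. Suppose $g$ is even and
$$g(r)=1+\varepsilon_n\{u(\sqrt p\,r)+o(1)\},$$
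with the $o(1)$ taken in $L^2(\sigma)$. We consider two cases.

* If $0<\varepsilon_n\to0$, put $\Psi(q)=\frac12\sum_k\hat u_k^2q^k$.
* If $\varepsilon_n=1$, let $U$ have density $1+u$ with respect to $N(0,1)$ and be independent of $Z$. Let $\Psi(q)$ be the Kullback–Leibler divergence of $\sqrt q\,U+\sqrt{1-q}\,Z$ from $N(0,1)$.

**Corollary 4 (sharp constants).** Suppose $n\varepsilon_n^2/p\to\lambda\in[0,\infty]$, and put
$$\lambda_c=\inf_{0<q<1}J(q)/\Psi(q)\in(0,\infty).$$
If $\lambda>\lambda_c$, then $\beta_n(\alpha)\to1$. If $\lambda<\lambda_c$, then $\beta_n(\alpha)\to1-\Phi(z_\alpha-\rho)$, with
$$\rho^2=-\tfrac12\log(1-2\lambda\hat u_2^2)-\lambda\hat u_2^2.$$

Three different transitions occur.

1. **Continuous.** Take Watson alternatives with $\kappa=\tau p^{3/2}/\sqrt n$, $\tau\ne0$ and $p=o(n)$. Then $u=\pm(z^2-1)$, $\lambda=\tau^2$ and $\Psi(q)=q^2$. Consistent tests exist exactly when $|\tau|\ge1/2$, the endpoint being the case $|b|=1$. Below this value, $\rho^2=-\frac12\log(1-4\tau^2)-2\tau^2$. By Proposition 9 the Bingham statistic has shift $2\tau^2<\rho$, so it is never efficient.
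2. **Discontinuous.** For $u=h_2+3h_4$ and $\varepsilon_n\to0$, taking $q=1/2$ gives $\lambda_c<1/4$. The envelope rises to a value below $1$ and then jumps to $1$.
3. **All or nothing.** If $\hat u_2=0$, the envelope jumps from $\alpha$ to $1$.

## 3. Preliminaries

We assume $p\ge4$. Constants $C$ do not depend on $n$. Norms of functions of $r$ refer to the law of $r=x\cdot\theta$ under $\sigma$.

The density of $z=\sqrt p\,r$ is proportional to $(1-z^2/p)_+^{(p-3)/2}$. It converges pointwise to the standard normal density. It is also at most $Ce^{-z^2/2}$, because $\frac{p-3}2\log(1-y)+\frac{py}2\le\frac32$ on $[0,1)$. We call this *Gaussian domination*. Since $\operatorname{Var}(z^2)\le2$, Cauchy–Schwarz gives $b_n^2\le2K$.

**Spherical harmonics.** We use the following standard facts [16]. Let $G_k$ be the Gegenbauer polynomials of $S$, normalized by $G_k(1)=1$. Let $d_k$ be the dimension of the space of harmonics of degree $k$. It increases with $k$, with $d_1=p$, $d_2=(p-1)(p+2)/2$, and $d_k\sim p^k/k!$ for fixed $k$. Then
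$$d_k\int G_k(x\cdot\theta)G_l(x\cdot\theta')\,\sigma(dx)=\mathbf 1_{k=l}\,G_k(\theta\cdot\theta'),\qquad G_k(r)=E\big(r+i\sqrt{1-r^2}\,\eta\big)^k,\tag{3}$$
where $\eta$ is one coordinate of a uniform unit vector in $\mathbb R^{p-1}$.

For fixed $k$, the second formula shows that $G_k(r)\to r^k$ uniformly. It also shows that the polynomial $\sqrt{d_k}\,G_k(z/\sqrt p)$ converges coefficientwise to $h_k(z)$. Moreover,
$$\sup_{k\ge j}|G_k(r)|\le\Pi_j(r):=E\big(r^2+(1-r^2)\eta^2\big)^{j/2}.\tag{4}$$
For fixed $j$, $\Pi_j(r)\to|r|^j$ uniformly, and $\Pi_3(r)\le C(|r|^3+p^{-3/2})$.

Expand $g=1+\sum_{k\ge1}\gamma_k\sqrt{d_k}\,G_k$, so that $\sum\gamma_k^2=\delta_n^2$. Since $G_1(r)=r$ and $G_2(r)=(pr^2-1)/(p-1)$,
$$n\gamma_1^2=a_n^2\sqrt p,\qquad n\gamma_2^2=b_n^2\,\frac{p(p+2)}{2(p-1)}.\tag{5}$$
By (3),
$$\int g_\theta\, g_{\theta'}\,d\sigma=1+\xi(\theta\cdot\theta'),\qquad\xi=\sum_{k\ge1}\gamma_k^2G_k.$$
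If $a_n$ is bounded, then
$$\|\xi\|_2^2=\sum_k\gamma_k^4/d_k\le\gamma_1^4/p+\delta_n^4/d_2=O(n^{-2}).\tag{6}$$
Passing from $g$ to $g^{(q)}$ multiplies $\gamma_k$ by $\lambda_k=q^{k(k+p-2)/(2(p-2))}$. This multiplier is at most $q^{k/2}$ and tends to $q^{k/2}$.

**Entropy.** Let $\varphi(y)=y\log y-y+1$, so that $0\le\varphi(y)\le(y-1)^2$. For a density $\pi$, write $\operatorname{Ent}\pi=\int\varphi(\pi)\,d\sigma$. Then
$$0\le H_n(q)\le\frac np\sum_k\gamma_k^2q^k\le Kq.\tag{7}$$

Let $I(\tau)$ be the Fisher information of $e^{\tau\Delta}g_\theta$, which is minus the $\tau$-derivative of its entropy. The sphere has Ricci curvature $p-2$, so the Bakry–Émery estimate [17] says that $e^{2(p-2)\tau}I(\tau)$ is nonincreasing. Hence
$$H_n'(q)=\frac{nI(\tau)}{2p(p-2)q}$$
is nonnegative and nondecreasing in $q$. Thus $H_n$ and $H$ are convex and nondecreasing. We extend $H$ continuously to $[0,1]$.

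For each $\epsilon>0$ there is $C_\epsilon$ such that, for all $y,y'\ge0$,
$$|\varphi(y)-\varphi(y')|\le\epsilon\{(y-1)^2+(y'-1)^2\}+C_\epsilon(y-y')^2.\tag{8}$$
If $y,y'\ge1/2$, this follows from $|\varphi'(x)|\le2|x-1|$ for $x\ge1/2$. If, say, $y<1/2$, the first term on the right is at least $\epsilon/4$. Uniform continuity then handles small $|y-y'|$, and the bound $\varphi(x)\le(x-1)^2$ handles the rest.

The next lemma explains why the heat flow appears.

**Lemma 5.** Let $\mu_n$ be probability measures on $S$, with means $m$ and covariance matrices $\Sigma$. Suppose that $|m|^2\to q<1$ and $\|\Sigma\|_F\to0$. Then $\pi=\int g_\theta\,\mu_n(d\theta)$ satisfies $(n/p)\operatorname{Ent}\pi\to H(q)$.

*Proof.* Let $\theta_0=m/|m|$, chosen arbitrarily if $m=0$. Let $\theta,\theta'$ be independent with law $\mu_n$. We have
$$E(\theta\cdot\theta'-|m|^2)^2=\|\Sigma\|_F^2+2m^\top\Sigma m\to0.$$
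So $\theta\cdot\theta'\to q$ in probability, and likewise $\theta\cdot\theta_0\to\sqrt q$. By (3),
$$\|\pi-g^{(q)}_{\theta_0}\|_2^2=\sum_k\gamma_k^2A_k,\qquad A_k=EG_k(\theta\cdot\theta')-2\lambda_kEG_k(\theta\cdot\theta_0)+\lambda_k^2 .$$
Each $A_k$ tends to $0$. By (4), $\limsup_n\sup_{k\ge j}|A_k|\le q^j+3q^{j/2}$. Hence $\sup_k|A_k|\to0$, and $\|\pi-g^{(q)}_{\theta_0}\|_2^2=o(p/n)$.

Both densities are within $\delta_n$ of $1$ in $L^2$. Therefore (8) gives
$$\limsup\big|(n/p)\operatorname{Ent}\pi-H_n(q)\big|\le2K\epsilon$$
for every $\epsilon>0$. ∎

Because it holds for every deterministic sequence, the lemma also holds for random $\mu_n$, with all limits in probability.

## 4. The exponential order of the likelihood ratio

Draw $\theta_*\sim\sigma$, and draw the sample from $P_{n,\theta_*}$. We add an auxiliary observation $Y=\sqrt{tp}\,\theta_*+W$, where $t\ge0$ and $W\sim N(0,I_p)$ is independent of everything else. The likelihood ratio of $(X_1,\dots,X_k,Y)$ with respect to $\sigma^{\otimes k}\otimes N(0,I_p)$ is
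$$Z_{k,t}=\int\prod_{i\le k}g(X_i\cdot\theta)\;e^{\sqrt{tp}\,Y\cdot\theta-tp/2}\,\sigma(d\theta).$$
Given these data, let $m_{k,t}$ and $\Sigma_{k,t}$ be the posterior mean and covariance of $\theta_*$. Let $\pi_{k,t}$ be the conditional density of $X_{k+1}$.

Define $F_n(k/n,t)=p^{-1}E\log Z_{k,t}\ge0$, and interpolate linearly in the first variable $s\in[0,1]$.

**Proposition 6.** For $s\in[0,1]$ and $t\ge0$,
$$F_n(s,t)\to v(s,t):=\max_{0\le q<1}\{sH(q)+tq/2-J(q)\}.$$

*Proof.* **Step 1: derivatives.** Since $Z_{k+1,t}/Z_{k,t}=\pi_{k,t}(X_{k+1})$,
$$\partial_sF_n=(n/p)\,E\operatorname{Ent}\pi_{k,t}\in[0,K]\qquad(k<sn<k+1).\tag{9}$$

For a bounded random vector $V$ observed as $Y=\sqrt t\,V+W$, the mutual information has first derivative $\frac12E\operatorname{tr}\operatorname{Cov}(V|Y)$ and second derivative $-\frac12E\|\operatorname{Cov}(V|Y)\|_F^2$ in $t$ [18, 19]. Also,
$$E\log Z_{k,t}=E\log Z_{k,0}+tp/2-I(\theta_*;Y\mid X_1,\dots,X_k).$$
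So at $s=k/n$,
$$\partial_tF_n=\tfrac12E|m_{k,t}|^2\in[0,\tfrac12],\qquad\partial_t^2F_n=\tfrac p2E\|\Sigma_{k,t}\|_F^2 .\tag{10}$$
In particular,
$$\int_0^\infty E\|\Sigma_{k,t}\|_F^2\,dt\le1/p.\tag{11}$$

**Step 2: concentration.** We claim that
$$\operatorname{Var}\log Z_{k,t}\le(K+t)p.\tag{12}$$
By rotation invariance, the conditional law of $\log Z_{k,t}$ given $\theta_*$ does not depend on $\theta_*$. We may therefore apply the Efron–Stein inequality conditionally on $\theta_*$.

Deleting $X_i$ changes $\log Z_{k,t}$ by $\log\pi(X_i)$, where $\pi$ is the conditional density of $X_i$ given the other data. Since $y\log^2y\le(y-1)^2$, the contribution of $X_i$ is at most $E\int(\pi-1)^2d\sigma\le\delta_n^2$. The gradient in $W$ is $\sqrt{tp}\,m_{k,t}$, so $W$ contributes at most $tp$ by the Gaussian Poincaré inequality. This proves (12).

**Step 3: subsequential limits.** By (9)–(11), every subsequence has a further subsequence along which:

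* $F_n\to F$ locally uniformly, where $F$ is Lipschitz and convex in $t$;
* $E\|\Sigma_{\lfloor sn\rfloor,t}\|_F^2\to0$ for almost every $(s,t)$.

It suffices to show that $F=v$. Since $|Y|^2/p\to1+t$ in probability, Laplace's method and (12) give
$$F(0,t)=\max_{|r|<1}\Big\{r\sqrt{t(1+t)}+\tfrac12\log(1-r^2)\Big\}-\frac t2=\frac{t-\log(1+t)}2=v(0,t).$$
By (9), $F(s,t)\le v(0,t)+K$, so $F(s,t)-t/2\to-\infty$ as $t\to\infty$. Convexity then forces $2\partial_tF<1$ wherever this derivative exists.

**Step 4: the limiting equation.** Fix $(s,t)$ with $t>0$ such that $F(s,\cdot)$ is differentiable at $t$ and $E\|\Sigma_{k,t}\|_F^2\to0$, where $k=\lfloor sn\rfloor$. Almost every point qualifies. Write $m=m_{k,t}$ and $\Sigma=\Sigma_{k,t}$. We show that
$$|m|^2\to2\partial_tF(s,t)\quad\text{in probability}.\tag{13}$$

Keeping $\theta_*$, $W$ and the sample fixed, let $A(y)=p^{-1}\log Z_{k,y^2}$ for $y>0$. The exponent in $Z_{k,y^2}$ is
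$$y\sqrt p\,W\cdot\theta+y^2p\,\theta_*\cdot\theta-y^2p/2,$$
so $A''\ge-3$. By (12), $A(y)\to F(s,y^2)$ in probability for each $y$. The derivative of the convex function $A(y)+3y^2/2$ lies between its difference quotients. Hence, at $y=\sqrt t$, we get $A'(y)\to2y\,\partial_tF(s,t)$ in probability.

On the other hand, with $V=Y/\sqrt p-ym$,
$$A'(y)=\frac{W\cdot m}{\sqrt p}+2y\,\theta_*\cdot m-y=y|m|^2+V\cdot(m-\theta_*)+\frac{W\cdot\theta_*}{\sqrt p}.$$
The last term tends to $0$ in probability. The vector $V$ is a function of the data, and $|V|=O_P(1)$. So the middle term has conditional second moment $V^\top\Sigma V=o_P(1)$. This proves (13).

Lemma 5 and (9) now show that $\partial_sF_n\to H(2\partial_tF)$ boundedly almost everywhere. Therefore
$$\partial_sF=H(2\partial_tF)\quad\text{almost everywhere}.\tag{14}$$

**Step 5: $F\ge v$.** Fix $q<1$, and let $c\ge0$ be the right derivative of $H$ at $q$. Convexity and (14) give $\partial_sF-2c\,\partial_tF\ge H(q)-cq$ almost everywhere. Integrate along almost every line of direction $(1,-2c)$, and use continuity:
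$$F(s,t)\ge v(0,t+2cs)+s(H(q)-cq)\ge tq/2-J(q)+sH(q).$$

**Step 6: $F\le v$.** The formula for $v$ defines a Lipschitz function on all of $\mathbb R^2$. At a point of differentiability, its gradient is $(H(q),q/2)$ for a maximizer $q$. Let $v_\epsilon$ be a mollification at scale $\epsilon$. Then $|v_\epsilon-v|\le(K+1)\epsilon$, and Jensen's inequality gives $\partial_sv_\epsilon\ge H(2\partial_tv_\epsilon)$.

Let $\omega$ be the modulus of continuity of $H$ on $[0,1]$. Fix $\zeta>0$, and take $\eta>0$ with $\omega(3\eta)<\zeta$. Since $F-v_\epsilon$ is bounded above, the function
$$F-v_\epsilon-\zeta s-\eta t$$
attains its maximum on $[0,1]\times[0,\infty)$ at some point $(s_0,t_0)$.

Suppose that $s_0>0$, and put $q_0=2\partial_tv_\epsilon(s_0,t_0)$. Maximality bounds the right derivative of $F$:
$$2\partial_t^+F(s_0,t_0)\le q_0+2\eta.$$
By convexity, $\partial_t^+F$ is an infimum of continuous difference quotients, so it is upper semicontinuous in $(s,t)$. Thus (14) gives $\partial_sF\le H(q_0)+\omega(3\eta)$ almost everywhere near $(s_0,t_0)$. By Fubini's theorem and continuity, for small $h>0$,
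$$F(s_0,t_0)-F(s_0-h,t_0)\le h\{H(q_0)+\omega(3\eta)\}.$$
But maximality bounds the left side below by $h\{H(q_0)+\zeta\}-o(h)$, a contradiction.

So $s_0=0$, and the maximum is at most $(K+1)\epsilon$. Let $\eta\to0$, and then let $\zeta,\epsilon\to0$. ∎

Since $L_n=Z_{n,0}$ and $v(1,0)=F_*$, Proposition 6 and (12) prove **Theorem 1(i)**.

From now on, $\mu$ denotes the posterior law of $\theta_*$ given $X_1,\dots,X_n$ alone.

**Proposition 7.** If $H<J$ on $(0,1)$, then
$$E_{P_n}\iint(\theta\cdot\theta')^2\,\mu(d\theta)\mu(d\theta')=E_{P_n}\Big\|\int\theta\theta^\top\mu(d\theta)\Big\|_F^2\to0 .$$

*Proof.* Fix $t>0$. By (11), there is $t_n\le t$ with $E\|\Sigma_{n,t_n}\|_F^2\le2/(tp)$. By conditional Jensen, the quantity in the statement is at most
$$E\|\Sigma_{n,t_n}+m_{n,t_n}m_{n,t_n}^\top\|_F^2\le\frac4{tp}+2E|m_{n,t_n}|^2\le\frac4{tp}+\frac{4F_n(1,2t)}t .$$
The last step uses (10), convexity and $F_n\ge0$. The upper limit is therefore at most $4v(1,2t)/t$.

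As $t\downarrow0$, any maximizer $q_t$ in $v(1,2t)$ tends to $0$, because $H<J$ on $(0,1)$. Since $v(1,2t)\le tq_t$, the result follows. ∎

## 5. The joint limit of paths and cycles

Let $T=((R_k)_{k\ge0},(B_k)_{k\ge2})$, and put
$$\nu(s,t)=\Big(\big(s^2t^k/\sqrt2\big)_{k\ge0},\ \big(t^k/\sqrt{2k}\big)_{k\ge2}\Big).$$
For $|b|<1$ we have $|\nu(a,b)|^2=\rho^2$. A Gaussian integral gives
$$E\exp\{ss'Z+tt'(Z^2-1)/2\}=\exp\langle\nu(s,t),\nu(s',t')\rangle\tag{15}$$
for $|tt'|<1$. The identity therefore also holds for formal power series.

In this section $s,t$ are formal variables. For a positive integer $N$, take independent $w_1,\dots,w_N\sim N(0,I_p)$, and set
$$u(x)=n^{-1/2}\sum_{l\le N}\Big\{s\,p^{1/4}\,w_l\cdot x+\tfrac12t\,p^{1/2}\,w_l^\top M(x)w_l\Big\},\qquad V=E_w\prod_{i\le n}(1+u(X_i)).$$

**Lemma 8.** The coefficient of $s^jt^k$ in $V$ is a polynomial in $N$ of degree at most $j+k$. The coefficient of $N^1$ in $V$ is $\langle\nu(s,t),T\rangle$.

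*Proof.* Expand the product and apply Wick's formula. Each selected index $i$ is a vertex of degree one (an $s$-term) or two (a $t$-term). Loops vanish because $\operatorname{tr}M_i=0$. So we obtain a sum over vertex-disjoint collections of paths and of cycles of length at least two.

The label $l$ is constant on each component, which gives one factor $N$ per component. The coefficient of $N^1$ is thus the sum over connected graphs.

The factor $\frac12$ at a vertex of degree two cancels the two orderings of its half-edges. In terms of ordered tuples of indices, a path then has weight $1/2$ and a $k$-cycle has weight $1/(2k)$. For $k=2$, this weight can be read from
$$E[w^\top M_1w\;w^\top M_2w]=2\operatorname{tr}(M_1M_2).$$
These are the weights in $\langle\nu(s,t),T\rangle$. ∎

**Proposition 9.** Assume (A), $a_n\to a\in\mathbb R$ and $b_n\to b$. Under $P_{n,\theta}$, the finite-dimensional distributions of $T$ converge to those of $\mathbf Z+\nu(a,b)$, where $\mathbf Z$ has independent standard normal coordinates. The choice $g=1$ gives the null limit $\mathbf Z$.

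*Proof.* Take $\ell$ copies $(u_j,V_j)$ of the construction, with their own $s_j,t_j,N_j$ and independent vectors $w_{jl}$. Then
$$E\prod_{j\le\ell}V_j=E_w(1+\mathcal Y/n)^n,\qquad\mathcal Y=\sum_{\emptyset\ne I\subset[\ell]}\mathcal Y_I,\qquad\mathcal Y_I=n\int g_\theta\prod_{j\in I}u_j\,d\sigma .$$

*Singletons.* We have $EX_1=e_1\theta$ and $EM_1=\frac{pe_2-1}{p-1}M(\theta)$. Hence
$$\mathcal Y_{\{j\}}=\sum_l\Big\{s_ja_n\,w_{jl}\cdot\theta+t_jb_n\frac p{p-1}\cdot\frac{(w_{jl}\cdot\theta)^2-|w_{jl}|^2/p}2\Big\}.$$

*Larger sets.* Split $g_\theta=1+(g_\theta-1)$. Each coefficient of $\mathcal Y_I$ is a sum of boundedly many terms
$$U=n^{1-|I|/2}\int\psi\prod_{j\in I}\mathcal E_j\,d\sigma,\qquad\psi\in\{1,\ g_\theta-1\}.$$
The $\mathcal E_j$ are independent random functions, each of the form $p^{1/4}w\cdot x$ or $\frac12p^{1/2}w^\top M(x)w$. Their covariance kernels are $z$ and $(z^2-1)/2$ respectively, where $z=\sqrt p\,x\cdot x'$. So the product $\mathcal K$ of these kernels has $\|\mathcal K\|_2=O(1)$, and
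$$EU^2=n^{2-|I|}\iint\psi(x)\psi(x')\mathcal K(x\cdot x')\,\sigma(dx)\sigma(dx').$$

For $\psi=1$, this is $O(n^{2-|I|})$. For $\psi=g_\theta-1$, it does not depend on $\theta$. Averaging over $\theta$ replaces $\psi(x)\psi(x')$ by $\xi(x\cdot x')$, so (6) gives $EU^2=O(n^{1-|I|})$.

Among the terms with $|I|\ge2$, only those with $|I|=2$ and $\psi=1$ can survive. For $I=\{j,j'\}$, they add up to
$$\sum_{l,l'}\Big\{s_js_{j'}\frac{w_{jl}\cdot w_{j'l'}}{\sqrt p}+t_jt_{j'}\frac{(w_{jl}\cdot w_{j'l'})^2-|w_{jl}|^2|w_{j'l'}|^2/p}{2(p+2)}\Big\}.$$

*The limit.* By the multivariate central limit theorem, the variables $w_{jl}\cdot\theta$ and $w_{jl}\cdot w_{j'l'}/\sqrt p$, $j<j'$, converge jointly to independent standard normals.

The coefficients of $\mathcal Y$ are Gaussian polynomials of bounded degree, and they are bounded in $L^2$. By Gaussian hypercontractivity, all their moments are bounded. Since $\mathcal Y$ has no constant term, we may pass to the limit in each coefficient of $E_w(1+\mathcal Y/n)^n$. With $\nu_j=\nu(s_j,t_j)$, formula (15) gives, coefficientwise,
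$$E\prod_jV_j\to\exp\Big\{\sum_jN_j\langle\nu_j,\nu(a,b)\rangle+\sum_{j<j'}N_jN_{j'}\langle\nu_j,\nu_{j'}\rangle\Big\}.$$

Each coefficient is a polynomial in $N_1,\dots,N_\ell$ whose degree is bounded independently of $n$. Convergence at all positive integers therefore implies convergence of its $N_1\cdots N_\ell$ coefficient.

On the left, that coefficient is $E\prod_j\langle\nu_j,T\rangle$, by Lemma 8. On the right, it is the sum over partitions of $[\ell]$ into singletons and pairs which, by Wick's formula, equals $E\prod_j\langle\nu_j,\mathbf Z+\nu(a,b)\rangle$. Thus all joint moments of $T$ converge to the stated Gaussian moments, which determine the law. ∎

## 6. The contiguous phase

*Proof of Theorem 1(ii).* The second moment of $L_n$ may diverge, so we truncate it. For $\epsilon>0$, let
$$\Omega_n=\mu^{\otimes2}\{|\theta\cdot\theta'|\le\epsilon\},\qquad\tilde L_n=L_n\sqrt{\Omega_n},$$
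with $\tilde L_n=0$ when $L_n=0$. By Proposition 7,
$$E_{Q_n}|L_n-\tilde L_n|=E_{P_n}(1-\sqrt{\Omega_n})\to0.$$
Let $r$ be the inner product of two independent uniform points of $S$. Fubini's theorem gives
$$E_{Q_n}\tilde L_n^2=E\big[(1+\xi(r))^n\mathbf 1_{|r|\le\epsilon}\big]\le E\big[e^{n\xi(r)}\mathbf 1_{|r|\le\epsilon}\big].\tag{16}$$
By (A), (4) and (5), with $z=\sqrt p\,r$,
$$n\xi(r)=a_n^2z+\big(b^2/2+o(1)\big)(z^2-1)+O\big(|r|z^2+p^{-1/2}\big).$$
Since $b^2<1$, we can fix $\epsilon$ so small that, for large $n$, this is at most $C+cz^2$ on $|r|\le\epsilon$, with $c<1/2$. Gaussian domination and (15) then give
$$\limsup E_{Q_n}\tilde L_n^2\le e^{\rho^2}.$$
In particular, $L_n$ is uniformly integrable under $Q_n$.

Let $(\mathbf Z,\Lambda)$ be a subsequential limit in law of $(T,L_n)$ under $Q_n$. Then $E\Lambda^2\le e^{\rho^2}$. Write $\nu=\nu(a,b)$ and $\Lambda_0=\exp(\langle\nu,\mathbf Z\rangle-\rho^2/2)$. For a bounded continuous function $\phi$ of finitely many coordinates, uniform integrability and Proposition 9 give
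$$E[\Lambda\phi(\mathbf Z)]=\lim E_{P_n}\phi(T)=E\phi(\mathbf Z+\nu)=E[\Lambda_0\phi(\mathbf Z)].$$
So $E[\Lambda\mid\mathbf Z]=\Lambda_0$. Since $E\Lambda_0^2=e^{\rho^2}\ge E\Lambda^2$, we conclude that $\Lambda=\Lambda_0$.

Hence $(T,\log L_n)\Rightarrow(\mathbf Z,\log\Lambda_0)$ under $Q_n$. Le Cam's first lemma gives mutual contiguity.

If the sums in (1) are cut at a fixed $D$, the remainder converges to a centred normal variable whose variance tends to $0$ as $D\to\infty$. A diagonal argument gives (1). The claims about power follow from the Neyman–Pearson lemma and Le Cam's third lemma. ∎

*Proof of Theorem 1(iv).* In case (ii), Proposition 7 gives
$$E(\hat\theta\cdot\theta_*)^2\le E\Big\|\int\theta\theta^\top d\mu\Big\|_F\to0.$$
If $F_*>0$, choose $\epsilon$ with $K\epsilon<F_*$. By (16) and (4) with $j=1$,
$$E_{P_n}[L_n\Omega_n]\le e^{Kp(\epsilon+o(1))}.$$
Part (i) now forces $\Omega_n\to0$ in $P_n$-probability. So a draw $\hat\theta$ from the posterior satisfies $|\hat\theta\cdot\theta_*|>\epsilon$ with probability tending to $1$. ∎

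## 7. The detectable phase

We prove Theorem 1(iii) by combining three tests. All are rotation invariant, so their power does not depend on $\theta$.

**Large first moment.** We have $E(X_1\cdot X_2)^2=e_2^2+(1-e_2)^2/(p-1)$. The variance formula for U-statistics therefore gives, for every $g$,
$$ER_0=(n-1)\sqrt{p/2}\;e_1^2,\qquad\operatorname{Var}R_0\le pe_2^2+2np\,e_1^2e_2+2.\tag{17}$$
Under (A), $\sqrt p\,e_2=p^{-1/2}+b_nn^{-1/2}\to0$. If $|a|=\infty$, the mean is asymptotic to $a_n^2/\sqrt2$ and the variance is $o(a_n^2)$. So $R_0\to\infty$ in probability.

**Large second moment.** Put
$$\omega_D^2=\sum_{k=2}^D\frac1{2k},\qquad S_D^\pm=\frac1{\omega_D}\sum_{k=2}^D\frac{(\pm1)^kB_k}{\sqrt{2k}}.$$
By Proposition 9, $S^\pm_D$ is asymptotically standard normal under the null. If $|a|<\infty$ and $|b|\ge1$, one of the two statistics is asymptotically normal with variance $1$ and mean at least $\omega_D$. Note that $\omega_D\to\infty$.

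**Large entropy.** We construct a statistic $\mathcal L\ge0$, not depending on $g$ or $K$, such that $E_{Q_n}\mathcal L=1$ and $P_n(\mathcal L>p)\to1$ whenever $F_*>0$.

For $j\ge2$, put $q_j=1-1/j$. Let $\mathcal G_j$ be the set of all $g^{(q_j)}$, as $g$ ranges over the densities with $\|g-1\|_2^2\le jp/n$. The coefficient vectors of its members, multiplied by $\sqrt{n/p}$, lie in the fixed compact set
$$\Big\{x\in\ell^2:\sum_kq_j^{-k}x_k^2\le j\Big\}.$$
So $\mathcal G_j$ contains a net of squared $L^2$-radius $j^{-3}p/n$ whose size is bounded in terms of $j$ alone.

Replace each net point $\bar g$ by $g'=(1-j^{-2})\bar g+j^{-2}$. Every $\tilde g\in\mathcal G_j$ then has some $g'$ with
$$\mathrm{KL}(\tilde g\,\|\,g')\le\int\frac{(\tilde g-g')^2}{g'}\,d\sigma\le j^2\big(2j^{-3}+2j^{-4}\cdot j\big)\frac pn=\frac{4p}{jn}.\tag{18}$$

Move the observations independently by the heat kernel corresponding to $q_j$. This preserves the null and turns $g$ into $g^{(q_j)}$. Let $\mathcal L_j$ be the average, over the densities $g'$, of their mixture likelihood ratios evaluated at the moved sample. Put
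$$\mathcal L=\sum_{j\ge2}2^{1-j}\mathcal L_j.$$
Then $E_{Q_n}\mathcal L=1$.

Suppose that $F_*>0$. Fix $j\ge K$ so large that $\max_q\{H(q_jq)-J(q)\}>2F_*/3$. Let $L$ and $L'$ be the mixture likelihood ratios for $\tilde g=g^{(q_j)}$ and for its approximant $g'$.

The limiting entropy profile of $\tilde g$ is $q\mapsto H(q_jq)$. By part (i), $\log L\ge2pF_*/3$ with probability tending to $1$. By (18) and convexity of the divergence, $E\log(L/L')\le4p/j$. Since $E(L'/L)\le1$, it follows that $E\log_+(L/L')\le4p/j+1$.

By Markov's inequality, $\log L'\ge pF_*/3$ with probability at least $1-12/(jF_*)-o(1)$. On this event $\mathcal L>p$ for large $n$. Letting $j\to\infty$ proves the claim.

**The combined test.** Choose $D(j)$ with $\omega_{D(j)}\ge2j$. Choose $c$ with
$$1-\Phi(c)+2\sum_{j\ge1}\big(1-\Phi(c+j)\big)<\alpha.$$
Reject if $R_0>c$, or $\mathcal L>p$, or $S^\pm_{D(j)}>c+j$ for some sign and some $j\le j_n$.

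If $j_n\to\infty$ slowly enough, the size is at most $\alpha$ for large $n$. This choice involves only the null distribution. For the remaining $n$, use the trivial test.

The power tends to $1$ if $|a|=\infty$ or $F_*>0$. If $|a|<\infty$ and $|b|\ge1$, its lower limit is at least $\Phi(j-c)$ for every $j$, so it again tends to $1$. ∎

## 8. Proofs of the corollaries

*Proof of Corollary 2.* Pass to a subsequence satisfying (B). If $|a|=\infty$, the Rayleigh test is consistent by Section 7.

Otherwise, view $u_n=\sqrt{n/p}\,(g-1)$ as a function of $z=\sqrt p\,r$. It is nondecreasing, centred and bounded in $L^2$. For an independent copy $z'$ of $z$,
$$E\big[(z-z')(u_n(z)-u_n(z'))\big]=2a_np^{-1/4}\to0.$$
The integrand is nonnegative, and $z-z'$ has a continuous limit law. So $u_n(z)-u_n(z')\to0$ in probability, and hence in $L^1$. As $u_n$ is centred, $u_n\to0$ in $L^1$. By interpolation, $u_n\to0$ in $L^{4/3}$.

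Each $\sqrt{d_k}\,G_k$ is bounded in $L^4$, so $\sqrt{n/p}\,\gamma_k\to0$ for every $k$. By (5) and (7), $b=0$ and $H=0$. Theorem 1(ii) and Proposition 9 show that the envelope and the Rayleigh power both tend to $1-\Phi(z_\alpha-a^2/\sqrt2)$. ∎

*Proof of Corollary 3.* **Sufficiency.** Put $\varepsilon=\kappa_n/\sqrt p=\tau_np^{1/4}/\sqrt n\to0$. The hypotheses give $|f(t)-1|\le C|t|e^{Ct^2}$ for all $t$. By Gaussian domination, $(f(\varepsilon z)-1)/\varepsilon-z\to0$ in $L^2$.

Thus $g=1+\varepsilon(z+o(1))$ in $L^2$. This gives $a_n=\tau_n+o(1)$ and $n\delta_n^2/p=O(p^{-1/2})$, so $b=0$ and $H=0$. Theorem 1(ii), applied along subsequences on which $\tau_n$ converges, gives (2).

**Necessity.** Suppose that $t_j\to\infty$ and $A_j=t_j^{-2}\log f(t_j)\to\infty$. Take
$$\kappa=2t_j,\qquad p=\lceil t_j^2\sqrt{A_j}\rceil,\qquad n=\lceil p^{3/2}/\kappa^2\rceil .$$
Then $\tau_n\to1$ and $n/\sqrt p\ge\sqrt{A_j}/4\to\infty$, so this sequence is admissible. The normalizing constant satisfies
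$$\int f(\kappa\, x\cdot\theta)\,\sigma(dx)\ge f(t_j)\,\sigma\{x\cdot\theta\ge\tfrac12\}\ge e^{A_jt_j^2-Cp}\to\infty.$$
So $g\to0$ uniformly on $[-1,0]$. In particular, $E(X_1\cdot\theta)_-=o(p^{-1/2})$.

By monotonicity, the law of $X_1\cdot\theta$ conditioned to be positive stochastically dominates the corresponding law under $\sigma$. Hence $e_1\ge c/\sqrt p$ for some $c>0$, and $e_2\le E|X_1\cdot\theta|\le2e_1$ for large $n$. In particular, $ne_1\to\infty$ and $n\sqrt p\,e_1^2\to\infty$.

By (17), $ER_0\to\infty$ and $\operatorname{Var}R_0=o((ER_0)^2)$. Thus $R_0\to\infty$ under $P_n$, while $R_0$ is tight under $Q_n$. But (2) would imply contiguity, by Le Cam's first lemma. So (2) fails. ∎

*Proof of Corollary 4.* The case $\lambda=\infty$ reduces to a finite $\lambda>\lambda_c$ by discarding observations. So let $\lambda<\infty$.

Gaussian domination gives $\gamma_k/\varepsilon_n\to\hat u_k$ and $\delta_n^2/\varepsilon_n^2\to Eu(Z)^2$. Hence (A) holds, $a=0$, and $b^2=2\lambda\hat u_2^2$.

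Fix $q<1$. Put $u_q=\sum_k\hat u_kq^{k/2}h_k$ and $y_n=(g^{(q)}-1)/\varepsilon_n$. Each term of the expansion of $y_n$ converges to the corresponding term of $u_q$. The tails beyond degree $j$ have norm at most $Cq^{j/2}$. So $y_n\Rightarrow u_q(Z)$, and $y_n^2$ is uniformly integrable.

We have $\varphi(1+\varepsilon y)\le\varepsilon^2y^2$, and $\varphi(1+\varepsilon y)/\varepsilon^2\to y^2/2$ locally uniformly as $\varepsilon\to0$. It follows that
$$H(q)=\tfrac\lambda2Eu_q(Z)^2\quad\text{if }\varepsilon_n\to0,\qquad H(q)=\lambda E\varphi(1+u_q(Z))\quad\text{if }\varepsilon_n=1.$$
In the second case, Mehler's formula identifies $1+u_q$ as the density of $\sqrt q\,U+\sqrt{1-q}\,Z$ with respect to $N(0,1)$. Thus $H=\lambda\Psi$ in both cases.

Since $0<\Psi(q)\le q^2Eu(Z)^2$ and $J(q)\ge q^2/4$, we have $0<\lambda_c<\infty$. As $q\to0$, $u_q/q\to\hat u_2h_2$ in $L^2$, so the same argument gives $\Psi(q)/q^2\to\hat u_2^2/2$. Since $J(q)/q^2\to1/4$, we get $2\lambda_c\hat u_2^2\le1$.

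Therefore $\lambda<\lambda_c$ implies both $H<J$ on $(0,1)$ and $|b|<1$, while $\lambda>\lambda_c$ implies $F_*>0$. Theorem 1 completes the proof. ∎
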